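# Computing ζ(1/2+it) in time t^{3/10+o(1)}

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that computes ζ(1/2+it) to within t^{−A}, for any fixed A, in t^{3/10}(log t)^{O(1)} bit operations. The best previous exponent was Hiary's 4/13. The main step is an exact reciprocity formula for cubic exponential sums, in which one Airy-type integral plays the part of the Mordell integral in Kuznetsov's formula for quadratic sums. A discrete version of the argument computes ∑_{n≤x} d(n) deterministically in x^{3/10}(log x)^{O(1)} bit operations, improving the recent randomized exponent 9/28.

## 1. Introduction

Write e(y)=exp(2πiy).

### Previous results

The Riemann–Siegel formula computes one value ζ(1/2+it) to within t^{−A} in t^{1/2+o(1)} operations. Schönhage [Sc] lowered the exponent to 3/8, and Heath-Brown lowered it to 1/3 (see [H2]). Hiary [H1] showed that the truncated theta function

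$$F_n(z,\tau)=\sum_{k=0}^n e(zk+\tau k^2)$$

can be computed in polylogarithmic time, which also gives the exponent 1/3. Kuznetsov [K] simplified that algorithm by means of an exact reciprocity formula whose remainder consists of two Mordell integrals.

In work first posted in 2007, Hiary [H2] reached the exponent 4/13 = 0.3076…. He proved [H2, Theorem 2.2] that a cubic sum of length N, with cubic coefficient at most M/N³ and M≤N, can be evaluated in polylogarithmic time after a precomputation costing about M⁴.

To my knowledge, 4/13 has not been improved. The method of Odlyzko and Schönhage [OS] is faster only on average over many values of t. Lewis and Brereton [LB] report exponents between 0.25 and 0.3, but for the bounded range 10²³≤t≤10³⁵, and with a cost that is a power of the reciprocal error tolerance.

A related problem is the exact computation of D(x)=∑_{n≤x}d(n). Polymath [P] and Sladkey [Sl] gave deterministic algorithms with exponent 1/3. Li [Li] recently gave a randomized algorithm with expected time x^{9/28+o(1)}, where 9/28 = 0.3214….

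### New results

All algorithms below are deterministic. Costs are bit operations on a random access machine, and implied constants are absolute. Real inputs are available to any requested precision.

**Theorem 1.** Let 0≤σ≤1, t≥2 and 1≤ω≤2, and let L≥2log₂t be an integer. The Hurwitz zeta value ζ(σ+it,ω), and in particular ζ(σ+it), can be computed to within 2^{−L} at cost

$$t^{3/10}L^{O(1)},$$

including all precomputation. More generally, for 1≤M≤t^{1/4}, the cost is (t/M)^{1/3}L^{O(1)} after a precomputation of cost M³L^{O(1)} that depends only on M and L.

The same exponent follows for any fixed Dirichlet L-function. Theorem 1 rests on the next result, which replaces Hiary's M⁴ by M³.

**Theorem 2.** Let L≥2 be an integer and 1≤M≤2^L. After a precomputation of cost M³L^{O(1)}, every sum

$$\sum_{n=0}^N (n/N)^j\,e(an+bn^2+cn^3)$$

with 1≤N≤2^L, 0≤j≤L, a,b∈ℝ/ℤ and |c|N³≤M can be computed to within 2^{−L} at cost L^{O(1)}.

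**Theorem 3.** For an integer x≥3, the value D(x) can be computed exactly at cost x^{3/10}(log x)^{O(1)}.

As in [H2] and [Li], the memory used is comparable to the running time. I have not optimized the logarithmic factors or implemented the algorithms.

### The method

Kuznetsov's formula makes the modular transformation of a theta sum exact, with all of its analytic content carried by one explicit integral. Our formula for cubic sums resembles it in this respect. Following Bombieri and Iwaniec [BI], we centre the sum at a point where the second derivative of the phase is a fraction p/q. With a Gaussian cutoff, the sum then factors exactly into a truncated theta function and a series

$$\sum_h e(\alpha h+\beta h^2)\,W(\lambda h+\eta),$$

where the integral W depends only on M.

Choosing p/q with least denominator forces |β|≤λ²/M. For λ in a dyadic range, the parameters α, β, λ, η then have about M/λ, M, M and λ distinguishable values. So a table of size about M³ serves every sum.

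These four parameters correspond to the four coincidence conditions of the Bombieri–Iwaniec method [Hu]. The use of tables built by the fast Fourier transform comes from [Sc] and [H2].

## 2. Preliminaries

We may assume that L is large. A computation is *fast* if it costs L^{O(1)}. An error is *negligible* if it is O(2^{−CL}), where C can be made as large as needed by adjusting constants.

Every cost below is polynomial in L. We may therefore invoke a result with L replaced by a fixed power of L, and such replacements are nested only a bounded number of times. In particular, factors of size 2^{L^{O(1)}} are absorbed by raising the working precision. Elementary functions and the error function at real arguments are computable in polynomial time.

**Lemma 1** ([K, Theorem 2]; see also [H1, Theorem 1.1]). For real z, τ and n≤2^L, the value F_n(z,τ) can be computed fast to within 2^{−L}.

**Lemma 2 (weights).** Let j≤L^{O(1)} and suppose that ∑_n|w(n)|(1+|n|)^{j+1}≤2^{L^{O(1)}}. If S(θ)=∑_n w(n)e(θn) can be computed fast at rational θ, then so can ∑_n n^j w(n).

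*Proof.* For θ>0,

$$\Big|n^j-\Big(\frac{e(\theta n)-1}{2\pi i\theta}\Big)^j\Big|\le \pi j\theta|n|^{j+1}.$$

Take θ=2^{−L^C} with C large. Up to a negligible error, the required sum is

$$(2\pi i\theta)^{-j}\sum_{r=0}^j(-1)^{j-r}\binom jr S(r\theta).\qquad∎$$

Call a function A(u) *admissible* if it is holomorphic and O(1) on |u|≤2 and its Taylor coefficients at 0 can be computed fast. On [0,1] it agrees with its Taylor polynomial of degree O(L) up to a negligible error. Lemma 2 therefore lets us insert an admissible weight A(n/N) into a sum over 0≤n≤N.

**Lemma 3 (tables).** Let d≤4 and ν≥1. Let F:ℝ^d→ℂ be smooth, with |∂_i^νF|≤BΩ_i^ν for each i. Take a rectangular grid with steps Δ_i≤1/(16Ω_i). Then Lagrange interpolation from ν^d neighbouring grid points recovers F at any point with error O(B2^{−ν}). It amplifies errors in the grid values by at most 2^{4ν}.

*Proof.* In one variable, use the nodes 0,Δ,…,(ν−1)Δ for a point of [0,Δ]. The Lagrange remainder is O(B(ΩΔ)^ν)=O(B16^{−ν}). The k-th basis polynomial is at most $\binom{\nu-1}{k}$ in absolute value, so the interpolation operator has norm at most 2^ν. If I_i denotes interpolation in the i-th variable, the result follows from

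$$1-I_1\cdots I_d=\sum_i I_1\cdots I_{i-1}(1-I_i).\qquad∎$$

We always take ν to be a large constant multiple of L. Tabulating F on a box with sides ℓ_i then requires L^{O(1)}∏(1+ℓ_iΩ_i) values.

## 3. Exact reciprocity

Fix M≥1. Put g(u)=e^{−πu²} and

$$W(\xi)=\int_{\mathbb R} g(u)\,e(Mu^3-\xi u)\,du,$$

$$T(\alpha,\beta,\lambda,\eta)=\sum_{h\in\mathbb Z}e(\alpha h+\beta h^2)\,W(\lambda h+\eta)\qquad(\lambda>0).$$

**Proposition 4.** Let P be a real cubic polynomial with leading coefficient c>0, and let K=(M/c)^{1/3}. Suppose that P″(v)=p/q, where q≥1 and the integers p′, q′ satisfy pp′−qq′=1. Put Q(y)=P(y)−py(y+q)/(2q). Then

$$\sum_{n\in\mathbb Z}g\Big(\frac{n-v}K\Big)e(P(n))=\frac Kq\,e(Q(v))\,F_{q-1}\Big(\frac p2,\frac p{2q}\Big)\,T(\alpha,\beta,\lambda,\eta),\tag{1}$$

where

$$\alpha=\frac{p'(q'-p)}2-\frac vq,\qquad \beta=-\frac{p'}{2q},\qquad \lambda=\frac Kq,\qquad \eta=-KQ'(v).$$

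*Proof.* The function χ(n)=e(pn(n+q)/(2q)) has period q and satisfies

$$\chi(r+m)=\chi(r)\chi(m)e(prm/q).$$

Let G(h)=∑_{r mod q}χ(r)e(hr/q), so that G(0)=F_{q−1}(p/2,p/(2q)). Replacing r by r−p′h gives

$$G(h)=G(0)\,\chi(-p'h)\,e(-p'h^2/q)=G(0)\,e\Big(-\frac{p'h^2}{2q}+\frac{p'(q'-p)h}{2}\Big).$$

The last step uses pp′=1+qq′ and h²≡h (mod 2).

Put φ(y)=g((y−v)/K)e(Q(y)). Since Q″(v)=0, we have

$$Q(y)=Q(v)+Q'(v)(y-v)+c(y-v)^3.$$

Hence

$$\hat\varphi(\xi)=\int\varphi(y)e(-\xi y)\,dy=K\,e(Q(v)-\xi v)\,W(K\xi-KQ'(v)).$$

The left side of (1) is ∑χ(n)φ(n). Poisson summation in each class modulo q turns it into $q^{-1}\sum_hG(h)\hat\varphi(h/q)$, which is the right side. ∎

The next lemma controls β.

**Lemma 5.** Let I be a closed interval of length δ>0 with rational endpoints. In polynomial time one can find p/q∈I and an integer p′ such that pp′≡1 (mod q) and |p′|≤2/(δq).

*Proof.* If I contains an integer, take q=1 and p′=0. Otherwise let p/q be the fraction of least denominator in I, found by continued fractions. It is the mediant of Farey neighbours p₁/q₁<p/q<p₂/q₂, with q₁+q₂=q.

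Both neighbours lie outside I, so their distance 1/(q₁q₂) exceeds δ. Since max(q₁,q₂)≥q/2, we get min(q₁,q₂)<2/(δq). Finally, pq₁≡1 and pq₂≡−1 (mod q), so either q₁ or −q₂ serves as p′. ∎

## 4. A table of size M³

For |τ|≤1/M define

$$U(y,\tau)=\int_{\mathbb R}W(\xi)\,e(y\xi+\tau\xi^2)\,d\xi.$$

**Lemma 6.**

- (a) For real ξ, |W(ξ)|≤1 and |W^{(ν)}(ξ)|≤(2πν)^ν.
- (b) For |Im ξ|≤1, W(ξ)≪exp(−π|Re ξ|/(6M)).
- (c) For real y and |τ|≤1/M, U(y,τ)≪Me^{−|y|/8}.

*Proof.* Part (a) follows from ∫g=1 and ∫|u|^νg(u)du≤ν^ν.

For real u and |z|≤1/(12M),

$$|g(u+iz)e(M(u+iz)^3)|=\exp(-\pi u^2+\pi z^2-6\pi Mu^2z+2\pi Mz^3)\le2e^{-\pi u^2/2}.$$

Move the contour defining W to the height z=−sgn(Re ξ)/(12M). There

$$|e(-\xi(u+iz))|\le\exp\big(-\pi|\operatorname{Re}\xi|/(6M)+2\pi|u|\big),$$

which gives (b).

For (c), move the contour to Im ξ=sgn(y)/48. There |e(yξ)|≤e^{−|y|/8} and |e(τξ²)|≤exp(π|Re ξ|/(12M)). Now apply (b). ∎

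**Proposition 7.** Let 1≤M≤2^L. After a precomputation of cost M³L^{O(1)}, the value T(α,β,λ,η) can be computed fast to within 2^{−L} whenever

$$|\alpha|,|\eta|\le2^L,\qquad 2^{-L}\le\lambda\le2^L,\qquad |\beta|\le\lambda^2/M.$$

In our application α, β, λ³ and η/λ are rational, so the comparisons in the proof can be made exactly.

*Proof.* Let Ξ=C₀ML with C₀ large. By Lemma 6(b), W(ξ) is negligible for |ξ|≥Ξ. So is the sum of |W| over any set of such points with spacing at least 1.

*Step 1: a table for W.* Poisson summation gives

$$\frac1{3\Xi}\sum_{u\in(3\Xi)^{-1}\mathbb Z}g(u)\,e(Mu^3-\xi u)=\sum_{m\in\mathbb Z}W(\xi+3m\Xi).$$

For |ξ|≤2Ξ, the terms with m≠0 are negligible, as are the terms with |u|>L. Thus one value of W costs ML^{O(1)}. By Lemmas 3 and 6(a), a table of W on [−Ξ,Ξ] needs ML^{O(1)} values. After spending M²L^{O(1)}, we can compute W fast at every real point.

*Step 2: λ>M.* Only O(L) terms of T have |λh+η|≤Ξ. Add them directly.

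*Step 3: 1≤λ≤M.* For every integer k,

$$T(\alpha,\beta,\lambda,\eta)=e(\alpha k+\beta k^2)\,T(\alpha+2\beta k,\beta,\lambda,\eta+k\lambda).$$

We may therefore assume that 0≤η<λ, and then that 0≤α<1. Let Λ be the power of two with Λ≤λ<2Λ. The parameters now lie in the box

$$0\le\alpha\le1,\qquad|\beta|\le4\Lambda^2/M,\qquad\Lambda\le\lambda\le2\Lambda,\qquad0\le\eta\le2\Lambda.$$

Put H=⌈Ξ/Λ⌉+2, so that H≍LM/Λ. On this box, T differs negligibly from its partial sum T_H over |h|≤H.

By Lemma 6(a), T_H satisfies the hypothesis of Lemma 3 on all of ℝ⁴, with B=2H+1 and the following values of Ω.

| Variable | Side of the box | Ω | Grid points, up to L^{O(1)} |
|---|---|---|---|
| α | 1 | 2πH | M/Λ |
| β | 8Λ²/M | 2πH² | M |
| λ | Λ | 2πνH | M |
| η | 2Λ | 2πν | Λ |

Take the step in α to be 1/S, where S is the power of two in [32πH,64πH). For each grid point (β,λ,η), compute the 2H+1 numbers e(βh²)W(λh+η) using Step 1. One fast Fourier transform of length S then gives T_H at all grid values of α. The total cost is

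$$(M\cdot M\cdot\Lambda)\cdot(M/\Lambda)\cdot L^{O(1)}=M^3L^{O(1)}.$$

Do this for each of the O(L) values of Λ. Queries are then answered by Lemma 3.

*Step 4: λ<1.* For any λ>0, put τ=β/λ² and y=α/λ−2τη. Then |τ|≤1/M. Apply Poisson summation to W(ξ)e(yξ+τξ²) on η+λℤ, which is justified by Lemma 6. This gives

$$\lambda\,e(y\eta+\tau\eta^2)\,T(\alpha,\beta,\lambda,\eta)=\sum_{m\in\mathbb Z}e(m\eta/\lambda)\,U(y-m/\lambda,\tau).\tag{2}$$

We first use (2) to compute U. Let J be a large integer multiple of L. If |y|>J/2, then U(y,τ) is negligible. Otherwise take λ=1, keep y and τ fixed, and average (2) over η=r/J for 0≤r<J. The left side can be computed fast by Step 3. The right side becomes ∑_mU(y−mJ,τ), which equals U(y,τ) up to a negligible error. So U can be computed fast.

When λ<1, Lemma 6(c) shows that only O(L) terms on the right of (2) are needed. Hence T can be computed fast in this case too. ∎

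## 5. Proof of Theorem 2

Build the tables of Proposition 7 for each M_k=8^k≤M, with L replaced by a sufficiently large fixed power of L. The total cost is M³L^{O(1)}.

Let P(y)=ay+by²+cy³. After rounding, reduction modulo 1 and complex conjugation, we may assume that the coefficients are rational with O(L) bits, that 0≤c≤1/2, and that still cN³≤M. By Lemma 2 it suffices to treat j=0.

If cN³≤1, then e(cN³u³) is admissible, and Lemmas 1 and 2 finish the proof. So assume cN³>1. Put K_k=2^kc^{−1/3}, and let k* be the largest k with K_k≤N. For 0≤k≤k* we have K_k≥1 and cK_k³=M_k≤M.

### 5.1. Gaussian cutoffs

Let K=K_k with k≤k*, and let v₀ be a rational number with L^{O(1)} bits. We show that

$$\sum_{n\in\mathbb Z}g\Big(\frac{n-v_0}K\Big)e(P(n))\tag{3}$$

can be computed fast.

Apply Lemma 5 to the interval [P″(v₀),P″(v₀+⌈K⌉)]. Its length δ is at least 6cK=6M_k/K². We obtain a rational v∈[v₀,v₀+2K] with P″(v)=p/q. The parameters of Proposition 4 satisfy

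$$|\beta|=\frac{|p'|}{2q}\le\frac1{\delta q^2}\le\frac{\lambda^2}{6M_k}.$$

So (1), Lemma 1 and Proposition 7 compute the sum centred at v fast.

Adding a linear term to P changes none of v, p, q, β and λ. By Lemma 2, we can therefore also compute the sum centred at v with a polynomial weight.

It remains to move the centre. Put u=(n−v)/K and s=(v−v₀)/K∈[0,2]. Then

$$g\Big(\frac{n-v_0}K\Big)=g(u)\,e^{-\pi s^2}e^{-2\pi su}.$$

Truncating the Taylor series of e^{−2πsu} after J terms leaves an error of at most

$$\frac{(4\pi|u|)^J}{J!}\,e^{4\pi|u|}\le2^{-J}e^{12\pi|u|}.$$

Since ∑_n g(u)e^{12π|u|}≪K, we may take J=O(L). This proves that (3) can be computed fast.

### 5.2. The sharp cutoff

Write g_V(y)=V^{−1}g(y/V) and

$$E_V(y)=\int_0^Ng_V(y-z)\,dz.$$

This is a difference of two error functions. If ϱ(y) is the distance from y to {0,N}, then

$$|\mathbf 1_{[0,N]}(y)-E_V(y)|\le g(\varrho(y)/V).\tag{4}$$

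We use the decomposition

$$\mathbf 1_{[0,N]}=(\mathbf 1_{[0,N]}-E_{2K_0})+\sum_{0\le k<k^*}(E_{2K_k}-E_{4K_k})+E_{2K_{k^*}}.\tag{5}$$

It has O(L) terms, and we sum each of them against e(P(n)).

*The first term.* By (4), only integers within LK₀ of 0 or N matter. Split these into O(L) intervals of length at most K₀, on each of which the indicator is constant.

On an interval starting at m, write n=m+K₀u. Then P(n) is a quadratic polynomial in n plus u³. The function E_{2K₀}(m+K₀u) is admissible, because its value at 0 lies in [0,1] and its u-derivative is a difference of two Gaussians that are bounded on |u|≤2. The function e(u³) is also admissible. Lemmas 1 and 2 therefore apply.

*The other terms.* Let K=K_k, and choose a rational Δ∈[K/(2L),K/L]. For V≥K, the product g_V(v−z)g_K(y−v) is a Gaussian in v of width at least K/√2. Its integral over v is $g_{\sqrt{V^2+K^2}}(y-z)$. By Poisson summation, its Riemann sum with step Δ has relative error O(e^{−πL²/2}). Integrating over z∈[0,N] gives

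$$\Delta\sum_{v\in\Delta\mathbb Z}E_V(v)\,g_K(y-v)=\big(1+O(e^{-\pi L^2/2})\big)E_{\sqrt{V^2+K^2}}(y).\tag{6}$$

We use V=√3·K and V=√15·K, which produce E_{2K} and E_{4K}. The error in (6) remains negligible when summed over all integers y.

Thus E_{2K}−E_{4K} is, up to a negligible error, a combination of the Gaussians g_K(y−v) with coefficients

$$\Delta\big(E_{\sqrt3K}(v)-E_{\sqrt{15}K}(v)\big).$$

By (4), only the O(L²) points v within LK of 0 or N matter. For the last term of (5) we have N<2K, so again only O(L²) points v matter.

Each of these Gaussians contributes a sum of the form (3). This proves Theorem 2. ∎

## 6. Proof of Theorem 1

Let s=σ+it, m=2L and X=⌈t⌉+2m. The Euler–Maclaurin formula (see [J]) writes ζ(s,ω) as

$$\sum_{0\le n<X}(n+\omega)^{-s}$$

plus O(m) explicit terms that can be computed fast, plus a remainder

$$\ll\frac{|s(s+1)\cdots(s+2m-1)|}{(2\pi)^{2m}}\,X^{1-2m}\le X(2\pi)^{-2m}.$$

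The remainder is negligible.

Let 1≤M≤t^{1/4}. Choose a rational ρ with

$$\tfrac18(M/t)^{1/3}\le\rho\le\tfrac14(M/t)^{1/3}.$$

Split the main sum into consecutive blocks n₀≤n≤n₀+N with N=⌊ρn₀⌋, shortening the last block if necessary. The block after n₀ starts beyond (1+ρ)n₀, so there are O(ρ^{−1}log X) blocks. A block with N=0 is a single term.

For any other block, put y=n₀+ω, n=n₀+Nu and z=Nu/y. Then

$$(n+\omega)^{-s}=y^{-s}\,e\Big(-\frac t{2\pi}\Big(z-\frac{z^2}2+\frac{z^3}3\Big)\Big)A(u),$$

where

$$A(u)=(1+z)^{-\sigma}\exp\Big(-it\Big(\log(1+z)-z+\frac{z^2}2-\frac{z^3}3\Big)\Big).$$

For |u|≤2 we have |z|≤2ρ≤t^{−1/4}/2. Hence t|z|⁴≤1, and A is admissible.

The phase is a cubic polynomial in n−n₀. Its leading coefficient c satisfies |c|N³≤tρ³≤M. Each block is therefore a combination of O(L) sums covered by Theorem 2.

The total cost is

$$\big(M^3+(t/M)^{1/3}\big)L^{O(1)}.$$

Taking M=t^{1/10} gives t^{3/10}L^{O(1)}. ∎

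## 7. Proof of Theorem 3

The notation in this section is independent of the preceding sections. The symbol Õ hides powers of log x, and ‖·‖ is the distance to the nearest integer. Assume that x is large, and put

$$R=\lceil x^{3/10}\rceil,\qquad M=x/R^3.$$

Then M≍x^{1/10} and M³≤R.

We cut the hyperbola XY=x into arcs, reduce each arc to a normal form with four parameters, and use a table of size Õ(M³). Sorting replaces the Fourier transform. As in [Li], a correction is needed for points close to the hyperbola. Here the table itself lists those points, so no factoring is required.

To count the corrections we use Shiu's theorem [Sh], which gives, for fixed C,

$$\#\{(X,Y)\in\mathbb Z_{>0}^2:|XY-x|\le CR\}=\sum_{|m-x|\le CR}d(m)\ll_C R\log x.\tag{7}$$

### 7.1. Profiles

A *profile* is a list of pairs (ỹ_i,r_i) of rationals with O(log x) bits and r_i>0.

**Lemma 8.** A profile of length n≤x can be preprocessed at cost Õ(n) so that the following holds. Let θ be a rational with O(log x) bits. Let y_i be real numbers with |y_i−ỹ_i−θ|≤r_i, and suppose that each ⌊y_i⌋ can be computed at cost Õ(1). Then ∑⌊y_i⌋ can be computed at cost Õ(1+k), where k is the number of indices with ‖y_i‖≤2r_i.

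*Proof.* Store ∑⌊ỹ_i⌋ and the sorted fractional parts of the ỹ_i. A binary search then gives ∑⌊ỹ_i+θ⌋.

We have ⌊y_i⌋=⌊ỹ_i+θ⌋ unless ‖ỹ_i+θ‖≤r_i. For each i, this last condition says that θ lies in a fixed arc of ℝ/ℤ. An interval tree [dB, §10.1] lists the arcs containing θ at cost Õ(1) plus Õ(1) per arc. Correct the listed terms one at a time. Each of them satisfies ‖y_i‖≤2r_i. ∎

We call the indices with ‖y_i‖≤2r_i *doubtful*.

### 7.2. Dissection

We use the dissection by rational tangents due to Voronoi [V], in a form close to [Sl]. For a lattice point Z=(X,Y), let

$$C_Z=\{(p,q)\in\mathbb R_{\ge0}^2\setminus\{0\}:\ pX+qY\le2\sqrt{xpq}\}.$$

This is a convex cone. It contains neither (1,0) nor (0,1) exactly when X,Y>0. In that case it is nonempty exactly when XY≤x, and it then contains (Y,X).

A *node* is a pair of nonnegative integer vectors v_k=(p_k,q_k), k=1,2, with p₁q₂−p₂q₁=1. Let 𝒩(v₁,v₂) count the points Z for which C_Z is nonempty and lies strictly between v₁ and v₂. Then D(x)=𝒩((1,0),(0,1)).

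Put v₃=v₁+v₂. For k=1,2,3, write

$$n_k=p_kq_k,\qquad c_k=\lfloor2\sqrt{xn_k}\rfloor,\qquad \ell_k=p_kX+q_kY.$$

A cone strictly between v₁ and v₂ either lies on one side of v₃ or contains v₃. The latter case is described by ℓ₁>c₁, ℓ₂>c₂ and ℓ₁+ℓ₂≤c₃. Since (ℓ₁,ℓ₂) ranges over ℤ², we obtain

$$\mathcal N(v_1,v_2)=\mathcal N(v_1,v_3)+\mathcal N(v_3,v_2)+\binom{c_3-c_1-c_2}{2}.\tag{8}$$

Apply (8) recursively. Stop at the two *end leaves* ((1,0),(R,1)) and ((1,R),(0,1)). Also stop at any node with positive entries and b:=p₁q₂+p₂q₁>R, and call it an *inner leaf*.

A node with positive entries and b=2m+1 has p₂q₁=m and p₁q₂=m+1. So the recursion visits

$$O\Big(R+\sum_{m\le R}d(m)d(m+1)\Big)=\tilde O(R)$$

nodes, by Cauchy–Schwarz and the bound ∑_{m≤R}d(m)²≪R log³R. It remains to evaluate the leaves.

### 7.3. End leaves

Each end leaf has the value

$$\sum_{1\le X<R\sqrt M}\big(\lfloor x/X\rfloor+RX-\lfloor2\sqrt{xR}\rfloor\big).$$

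Only the sum of ⌊x/X⌋ needs work. Add the terms with X<R directly. Split the rest into consecutive blocks X=v+i, 0≤i<K, where K is the largest power of two not exceeding v/R. There are Õ(R) blocks, and K≤√M. Add the final incomplete block directly.

On a block,

$$\Big|\frac x{v+i}-\frac xv+\frac x{v^2}i-\frac x{v^3}i^2\Big|\le\frac{xK^3}{v^4}\le\frac x{KR^4}\le\frac1K.$$

Round the linear and quadratic coefficients to multiples of K^{−2} and K^{−3}. Remove their integer parts, whose contribution is summed in closed form. Lemma 8 then applies with θ=x/v and one of the profiles

$$\tilde y_i=\frac{a_1i}{K^2}+\frac{a_2i^2}{K^3},\qquad r_i=\frac3K\qquad(0\le a_1<K^2,\ 0\le a_2<K^3).$$

The total length of these profiles is ∑_K K⁶≪M³.

A doubtful index has ‖x/X‖≤6/K. It therefore yields a point (X,Y) with |XY−x|≤6X/K≪R, and different indices yield different points. By (7), the end leaves cost Õ(R).

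### 7.4. Inner leaves

**Normal form.** For an inner leaf, the lines ℓ_k=2√(xn_k), k=1,2, are tangent to the hyperbola. The number 𝒩 counts the lattice points in the curvilinear triangle between these two tangents (excluded) and the hyperbola (included).

We have

$$b^2-4n_1n_2=1,\qquad XY=b\ell_1\ell_2-n_2\ell_1^2-n_1\ell_2^2.$$

Define ε, A₁, A₂ and coordinates w₁, w₂ by

$$1+\varepsilon=\frac b{\sqrt{b^2-1}},\qquad A_k=2\varepsilon\sqrt{xn_k},\qquad \ell_k=2\sqrt{xn_k}+A_kw_k.$$

Then 4n₁n₂=1/(ε(2+ε)), and substitution gives

$$XY-x=\frac{x\varepsilon}{2+\varepsilon}\Big((4+2\varepsilon)w_1w_2-(1-w_1-w_2)^2\Big).\tag{9}$$

Since b>R,

$$\varepsilon\le b^{-2}\le R^{-2}\le1/M,\qquad A_1A_2=2\varepsilon^2x\sqrt{b^2-1}\le2M.\tag{10}$$

The points of tangency are (w₁,w₂)=(0,1) and (1,0). The arc between them is w₂=ψ_ε(w₁), where

$$\psi_\varepsilon(w)=1+(1+\varepsilon)w-\sqrt{(2+\varepsilon)w(2+\varepsilon w)}.$$

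On [0,1] we have ψ_ε=ψ₀+O(ε), and ψ₀(w)=(1−√w)².

Put η_k=c_k+1−2√(xn_k)∈(0,1]. Lattice points are the points with A_kw_k∈η_k+ℤ for k=1,2. Hence

$$\mathcal N=\sum_{0\le i<A_1-\eta_1}(\lfloor y_i\rfloor+1),\qquad y_i=A_2\,\psi_\varepsilon\Big(\frac{i+\eta_1}{A_1}\Big)-\eta_2.\tag{11}$$

Each ⌊y_i⌋ can be found exactly at cost Õ(1). Indeed, for ℓ₁=c₁+1+i, the condition XY≤x is a quadratic inequality in ℓ₂ with integer coefficients.

These formulas are symmetric in the two indices, so we may assume A₁≤A₂. By (10), A₁≤√(2M). If A₁<10, evaluate (11) directly. Otherwise 10≤A₁≤A₂≤M.

**The table.** Approximate A₁ and A₂, with relative error at most 1/M, by numbers Ã₁ and Ã₂ from a fixed set of O(M log M) rationals in [9,M]. Round η₁ down to a multiple η̃ of Ã₁/M. For 1≤i≤Ã₁−2, define a profile by

$$\tilde w=\frac{i+\tilde\eta}{\tilde A_1},\qquad \tilde y_i=\tilde A_2\,\psi_0(\tilde w),\qquad r_i=\frac{C\tilde A_2}{M\sqrt{\tilde w}}.$$

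Here C is a large constant, and the entries are rounded to O(log x) bits.

For each pair (Ã₁,Ã₂) there are O(M/Ã₁) profiles, each of length at most Ã₁. So all the profiles together have length Õ(M³).

The profile covers all but O(1) terms of (11), and we evaluate those directly. For the other terms, w=(i+η₁)/A₁ satisfies

$$|w-\tilde w|\ll1/M,\qquad w\asymp\tilde w\gg M^{-1/2}.$$

Since |√w−√w̃|≤|w−w̃|/√w̃ and ε≤1/M, it follows that

$$|y_i-\tilde y_i+\eta_2|\ll\frac{A_2}{M\sqrt{\tilde w}}.$$

Thus Lemma 8 applies for large C, with θ a rational approximation to −η₂.

**Counting doubtful indices.** A doubtful index yields a lattice point with coordinates

$$(w_1,w_2)=(w,\ \psi_0(w)+\delta),\qquad |\delta|\ll\frac1{M\sqrt w}.$$

At this point,

$$4w_1w_2-(1-w_1-w_2)^2=\delta(4\sqrt w-\delta)\ll1/M.$$

By (9) and (10),

$$|XY-x|\ll x\varepsilon/M\le R.$$

We must check that different leaves do not produce the same point too often. Consider the open triangle w₁,w₂>0, w₁+w₂<1. It lies in the open sector from the origin X=Y=0 through the two points of tangency. These sectors lie in the positive quadrant and are disjoint for different leaves.

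Our point lies in this triangle unless

$$|\delta|\ge\min\big((1-\sqrt w)^2,\ 2\sqrt w\,(1-\sqrt w)\big).$$

For w≤1/2 this forces w≪1/M. For w>1/2 it forces 1−w≪M^{−1/2}. The values of w have spacing 1/A₁≫M^{−1/2}, so each leaf has only O(1) such indices.

All remaining doubtful indices, over all inner leaves, yield distinct points counted by (7). There are therefore Õ(R) doubtful indices in total.

The recursion, the tables and the corrections together cost Õ(R+M³)=Õ(x^{3/10}). This proves Theorem 3. ∎
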